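# Entropy contraction and the cost of Hamiltonian Monte Carlo for φ⁴ field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the cost of Hamiltonian Monte Carlo (HMC) for the renormalized $\varphi^4$ model on a torus of dimension two or three, at arbitrary coupling and mass. On a lattice with $n=N^d$ sites, Metropolis-adjusted leapfrog HMC, preceded by a short unadjusted thermalization, reaches total variation accuracy $\delta$ after $n^{1/4}N\,\mathrm{polylog}(N/\delta)$ gradient evaluations. This extends the cost law of the free field to an interacting, non-convex theory, and no warm start is needed. The proof rests on a transport inequality along trajectories. The same inequality gives a dimension-free entropy contraction for exact HMC under a log-Sobolev inequality and a lower Hessian bound.

## 1. Introduction

Hamiltonian Monte Carlo was invented to simulate lattice field theories [14], and two scaling rules govern its use there. On a lattice with $n$ sites, a step size of order $n^{-1/4}$ keeps the acceptance probability bounded below [5, 12]. With trajectories of random length, the number of steps grows only linearly in the correlation length $\xi$ [18]. Together the rules predict $n^{5/4}\xi$ operations per independent sample. Both come from calculations for Gaussian or product measures, and it is not evident that they survive an interaction. In four dimensions, perturbative arguments suggest that the second one fails [25].

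Bou-Rabee and Eberle [8] proved bounds that are uniform in the discretization for exact preconditioned HMC on path measures with a Lipschitz force. They left aside time discretization, Metropolis adjustment, and HMC without preconditioning. For convex potentials these matters are now much better understood. Exact randomized HMC has accelerated rates in $L^2$ [24] and in relative entropy [27], and [22] gives the entropy result for Langevin dynamics. Bou-Rabee [6, 7] proved acceleration for Metropolis-adjusted schemes from a warm start. Oberdörster [28] combined it with the dimension exponent $1/4$ of [11] for an adjusted kinetic Langevin sampler.

Renormalized field theories lie outside this theory, because the mass counterterm makes them increasingly non-convex as the lattice is refined. Barashkov, Di Gesù and Laarne [3] obtained cutoff-uniform $L^2$ rates for the two-dimensional $\varphi^4$ and sine-Gordon models. Li and Lu [20] obtained entropy decay for sine-Gordon. Both papers concern continuous-time Langevin dynamics. Moreover, an $L^2$ rate says little about thermalization, since the density of a simple initial law is exponentially large in $n$.

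We prove the predicted cost as an upper bound, up to logarithms, for the implementable algorithm in the continuum limit of the $\varphi^4_2$ and $\varphi^4_3$ models (Theorem 2.2). We know of no earlier bound of this order for HMC in a renormalized interacting theory. We also prove that exact HMC contracts relative entropy for semiconvex potentials with a log-Sobolev inequality, at a rate of the same order as the $L^2$ rate of [24] (Theorem 2.1). The entropy result of [27] requires convexity, and the Rényi rates of [23] for kinetic samplers with semiconvex potentials depend on the initial divergence.

As in [22, 27], we test the equation of motion against an optimal transport displacement. There are three further ingredients.

1. We transport to an arbitrary comparison measure, not necessarily to the target. This lets a log-Sobolev inequality replace convexity.
2. The $\varphi^4$ action satisfies the convexity inequality, with a logarithmic defect, between an *arbitrary* configuration and a *typical* one. The expansion around a typical field is in the spirit of Da Prato and Debussche [13].
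3. Individual discretization errors in the entropy balance have size $h^2n$, which is about $\sqrt n$ at the relevant step size $h$. We show that they cancel, by interpolating the leapfrog orbit with a spline and using that relative entropy is non-negative.

The passage from entropy contraction to conductance follows an idea of [7], and a different inequality for the velocity entropy between grid times appears in [6]. Unadjusted HMC was used to produce a warm start for Gaussian targets in [1].

Our result has limits. The physical volume is fixed, and the powers of the logarithm are large. The Metropolis test is omitted during thermalization. We do not prove a matching lower bound for the interacting model.

Section 2 states the results. Section 3 contains the transport inequality, Section 4 the a priori bounds, and Section 5 the proofs of the theorems.

## 2. Main results

For a potential $S$ on $\mathbb R^n$, let
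$$\mu\propto e^{-S},\qquad H(x,v)=S(x)+|v|^2/2,\qquad \hat\mu=\mu\otimes\mathcal N(0,I).$$
We write $\mathrm{KL}(\cdot)$ for the relative entropy of a law or random variable with respect to $\mu$, or with respect to $\hat\mu$ on phase space. We write $\mathrm{KL}(v|x)$ for the expected relative entropy of the conditional law of $v$ with respect to $\mathcal N(0,I)$. It increases under further conditioning, and
$$\mathrm{KL}(x,v)=\mathrm{KL}(x)+\mathrm{KL}(v|x),\qquad E\big|E[v|x]\big|^2\le2\,\mathrm{KL}(v|x).\tag{2.1}$$
Let $\mathcal I(\nu)=\int|\nabla\log(d\nu/d\mu)|^2d\nu$, and let $W$ be the $L^2$ Wasserstein distance. The inequality $\mathrm{LSI}(\alpha)$ means $\mathrm{KL}\le \mathcal I/(2\alpha)$.

### 2.1. Exact HMC without convexity

Let $\pi_T$ be the kernel that draws a standard Gaussian velocity and follows $q''=-\nabla S(q)$ for a duration uniformly distributed on $[0,T]$.

**Theorem 2.1.** *Suppose that $S\in C^2$ has a Lipschitz gradient, that $\nabla^2S\ge-K$ with $K\ge0$, and that $\mu$ satisfies $\mathrm{LSI}(\alpha)$. Then for all $T>0$ and all $\nu$,*
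$$\mathrm{KL}(\nu\pi_T)\le(1-c)\,\mathrm{KL}(\nu),\qquad c=\frac1{30}\left(1-\exp\Big(-\frac{2\alpha T^2}{2+KT^2}\Big)\right).$$

For $T=(\alpha+K)^{-1/2}$, the rate per unit time is of order $\alpha/\sqrt{\alpha+K}$.

**Example.** The discretized measures for transition path sampling and path integral molecular dynamics in [8, Section 3] are log-Lipschitz perturbations of Gaussians. In the discrete $L^2$ metric, $K$ and $1/\alpha$ are bounded independently of the grid, the latter by [10]. Hence HMC with random durations has a dimension-free entropy rate for these measures without preconditioning.

### 2.2. The φ⁴ model

Let $d\in\{2,3\}$, let $N$ be a power of two, and set $\varepsilon=1/N$, $\Lambda=(\mathbb Z/N\mathbb Z)^d$ and $n=N^d$. Let $\Delta$ be the nearest-neighbour Laplacian and $G=(\varepsilon^2-\Delta)^{-1}$. Fix $\lambda>0$ and $m\in\mathbb R$. In lattice units, the renormalized action on the unit torus is
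$$S(\varphi)=\frac12\langle\varphi,-\Delta\varphi\rangle+\sum_{i\in\Lambda}\Big(\frac g4\varphi_i^4+\frac r2\varphi_i^2\Big),\tag{2.2}$$
$$g=\lambda\varepsilon^{4-d},\qquad r=m\varepsilon^2-3gG_{00}+6g^2\sum_iG_{0i}^3 .$$
The longest length scale is $N$ lattice spacings.

Constants $C,c>0$ may depend on $\lambda$ and $m$, unless they are called absolute. We take $N$ large enough that $g,|r|\le1$, and record that
$$|r|\le Cg\log N,\qquad g\le\lambda\varepsilon,\qquad gn\ge\lambda,\qquad g^3n\le\lambda^3.\tag{2.3}$$

We use three known facts.

**(F1)** The measure $\mu$ satisfies $\mathrm{LSI}(c\varepsilon^2)$. This is [4, Theorem 1.1] in lattice units. Its hypothesis, a bounded susceptibility, holds in fixed volume for all $\lambda$ and $m$; see [4, Section 1] and [16].

**(F2)** The covariance of $\mu$ is at most $CG$ as a quadratic form. This is the infrared bound [15] for the non-constant modes, and it follows from (F1) for the constant mode.

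**(F3)** Even with a site-dependent coefficient $r$, the Griffiths and Lebowitz inequalities give
$$0\le\operatorname{Cov}(\varphi_i\varphi_j,\varphi_k^2)\le2E[\varphi_i\varphi_k]\,E[\varphi_j\varphi_k].$$
For $\theta\ge0$ and $t\in\mathbb R$, the GHS inequality gives $\log Ee^{t\langle\theta,\varphi\rangle}\le t^2\operatorname{Var}\langle\theta,\varphi\rangle/2$. See [19, 29].

### 2.3. Numerical HMC

The leapfrog map $\psi_h(q_0,v_0)=(q_1,v_1)$ is given by
$$q_1=q_0+hv_0-\tfrac{h^2}2\nabla S(q_0),\qquad v_1=v_0-\tfrac h2\big(\nabla S(q_0)+\nabla S(q_1)\big).$$
It preserves volume. We write $z_j=(q_j,v_j)=\psi_h^j(z_0)$ for $j\in\mathbb Z$.

**Algorithm 2.1.** Given $h$, let $J=\lceil N/h\rceil$. A proposal from $q_0$ is $q_j$, where $v_0\sim\mathcal N(0,I)$ and $j$ is independent and uniform on $\{0,\dots,J\}$.

- **Step 1.** Perform $k_1$ transitions in which the proposal is always accepted.
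- **Step 2.** Perform $k_2$ transitions in which it is accepted with probability $\frac12\min(1,e^{H(z_0)-H(z_j)})$.

The kernel in Step 2 is lazy and reversible with respect to $\mu$ [9].

### 2.4. Quantitative bounds for the distance to the target

**Theorem 2.2.** *There are constants $a_1,a_2,a_3,N_0$, depending only on $\lambda$ and $m$, with the following property. Let $N\ge N_0$, $\delta\in(0,1)$ and $\ell=\log(N/\delta)$. Suppose that the initial law $\nu_0$ is supported in $\{S\le n\ell\}$ and satisfies $\mathrm{KL}(\nu_0)\le n^2$. If*
$$k_1=\lceil a_1\ell\rceil,\qquad h\le\ell^{-a_2}n^{-1/4},\qquad k_2\ge\ell^{a_3},$$
*then the output of Algorithm 2.1 is within $\delta$ of $\mu$ in total variation.*

*For the largest such $h$ and the smallest such $k_2$, the algorithm uses at most $\ell^C n^{1/4}N$ gradient evaluations and $\ell^Cn^{5/4}N$ arithmetic operations.*

**Remark 2.3.** The assumptions on $\nu_0$ hold for the hot start, uniform on $[-1,1]^\Lambda$. They also hold for the jittered cold start, uniform on $[-1/n,1/n]^\Lambda$. Up to logarithms, the number of gradient evaluations is $N^{3/2}$ for $d=2$ and $N^{7/4}$ for $d=3$.

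**Remark 2.4.** Even for exact HMC, Theorem 2.1 would not suffice here. For $d=3$, the smallest eigenvalue of $\nabla^2S(0)$ is of order $-\varepsilon$, whereas $\alpha$ is of order $\varepsilon^2$.

## 3. A transport inequality along trajectories

Let $P_t$ be the semigroup of $dX=-\nabla S(X)dt+\sqrt2\,dB$. We use the following standard bounds [2, 30]. Under $\mathrm{LSI}(\alpha)$,
$$\mathrm{KL}(\sigma P_t)\le e^{-2\alpha t}\mathrm{KL}(\sigma),\quad W^2(\sigma,\sigma P_t)\le t\big(\mathrm{KL}(\sigma)-\mathrm{KL}(\sigma P_t)\big),\quad W^2(\sigma,\mu)\le\tfrac2\alpha\mathrm{KL}(\sigma).\tag{3.1}$$
If $\nabla^2S\ge-1$, as for (2.2), then
$$W(\sigma P_t,\sigma'P_t)\le e^tW(\sigma,\sigma'),\qquad W(\sigma P_t,\sigma)\le te^t\mathcal I(\sigma)^{1/2},\tag{3.2}$$
$$\mathrm{KL}(\sigma)\le\mathrm{KL}(\sigma')+W(\sigma,\sigma')\,\mathcal I(\sigma)^{1/2}+W^2(\sigma,\sigma')/2.\tag{3.3}$$

Define
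$$\mathcal B(x,y)=S(y)-S(x)-\langle\nabla S(x),y-x\rangle,\qquad\kappa(t)=\frac1T\cos^2\frac{\pi t}{2T}\quad(|t|\le T).$$

**Lemma 3.1.** *Let $(q(t))_{|t|\le T}$ be a random $C^2$ path such that $q,q',q''$ and $\nabla S(q)$ have bounded second moments. Set*
$$e(t)=q''(t)+\nabla S(q(t)),\qquad\bar D=\frac1{2T}\int_{-T}^T\mathrm{KL}(q'(t)|q(t))\,dt.$$
*Let $\tau$ be independent of the path, with density $\kappa$, and let $\sigma$ be the law of $x=q(\tau)$. Let $\sigma'$ be another law. Assume that both laws have finite relative entropy and integrate $|S|$ and $|\cdot|^2$. If $y\sim\sigma'$ is optimally coupled with $x$, then*
$$\mathrm{KL}(\sigma)-\mathrm{KL}(\sigma')+E\mathcal B(x,y)\le14\bar D+T^{-2}E|x-y|^2+E\langle e(\tau),x-y\rangle.$$

*Proof.* By the theorems of Brenier and McCann [26], $y=\nabla\Psi(x)$ for a convex function $\Psi$. Its Alexandrov Hessian $M=\nabla^2\Psi(x)$ satisfies $\sigma(x)=\sigma'(y)\det M$ almost surely, where laws are identified with their densities.

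Let $v=q'(\tau)$ and $f=q''(\tau)+(\kappa'/\kappa)(\tau)v$. For smooth $F$ with bounded Hessian, integrating the derivative of $\kappa\langle q',\nabla F(q)\rangle$ over $[-T,T]$ gives
$$E\langle v,\nabla^2F(x)v\rangle+E\langle f,\nabla F(x)\rangle=0.$$
Apply this to mollifications of the convex Lipschitz function $\inf_z(\Psi(z)+a|\cdot-z|)$. Remove the mollification, and then let $a\to\infty$. At each stage the gradients and Hessians converge $\sigma$-almost everywhere. The Hessians are non-negative. The gradients are dominated first by $a$ and then by $|y|$. Fatou's lemma and dominated convergence yield $E\langle v,Mv\rangle+E\langle f,y\rangle\le0$. Subtracting this from the identity for $F=|\cdot|^2/2$ gives
$$0\le E\langle v,(I-M)v\rangle+E\langle f,x-y\rangle.\tag{3.4}$$

The variational formula for relative entropy, applied conditionally on $x$, shows that
$$E\langle v,(I-M)v\rangle\le2\,\mathrm{KL}(v|x)-E\log\det M.$$
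Here $\mathrm{KL}(v|x)\le\mathrm{KL}(v|x,\tau)\le2\bar D$. By the Jacobian equation,
$$E\log\det M+E\langle\nabla S(x),x-y\rangle=\mathrm{KL}(\sigma)-\mathrm{KL}(\sigma')+E\mathcal B(x,y).$$
Finally, $\kappa'^2/\kappa\le\pi^2/T^3$ and $y$ is a function of $x$. Hence (2.1) gives
$$E\big\langle(\kappa'/\kappa)(\tau)v,x-y\big\rangle\le\frac{2\pi}T\big(\bar D\,E|x-y|^2\big)^{1/2}\le\pi^2\bar D+T^{-2}E|x-y|^2.$$
Insert these relations into (3.4), and use $4+\pi^2\le14$. ∎

## 4. A priori bounds

In this section $S$ is the action (2.2), and $\eta=hn^{1/4}\le\ell^{-a_2}$. We write $A\lesssim B$ if $A\le\ell^CB$, where $C$ does not depend on $N,\delta,h$ or $a_2$. The constant $a_2$ is chosen last. Thus any quantity $\lesssim\eta$ can be made smaller than a prescribed negative power of $\ell$.

### 4.1. Bounds for the action

**Lemma 4.1.** *There is a function $K\ge1$ on $\mathbb R^\Lambda$ with*
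$$\mu(K>t)\le Cn\exp(-ct^{1/4}/\log N)\tag{4.1}$$
*such that, for all $x,y\in\mathbb R^\Lambda$ and $w=x-y$,*
$$\mathcal B(x,y)\ge\frac14\langle w,-\Delta w\rangle+\frac g2\sum_iw_i^4-(K(y)-1)\,\varepsilon^2|w|^2.$$

*Proof.* In this proof we use continuum units. Fields are multiplied by $\varepsilon^{1-d/2}$, integrals and $L^p$ norms refer to $n^{-1}\sum_i$, and $\partial$ is $N$ times the lattice gradient. Put $[y^2]=y^2-E_\mu\varphi_0^2$. Expanding the quartic term gives
$$\mathcal B(x,y)=\int\Big(\frac12|\partial w|^2+\frac{3\lambda}2[y^2]w^2+2\lambda yw^3+\frac{3\lambda}4w^4+\frac{m_*}2w^2\Big),\tag{4.2}$$
where $m_*=3\lambda E_\mu\varphi_0^2+r/\varepsilon^2$. This number is the expected second derivative of $S$ in the constant direction. By integration by parts it equals the expected square of the first derivative, so $m_*\ge0$.

*Block averages.* Let $\theta$ be the indicator of a dyadic cube of side $2^{-j}$, normalized to have integral one. Let $\Sigma_t$ be the two-point function of $\mu$ tilted by $\exp(t\int\theta\varphi^2)$. Let $F(t)$ be the Hilbert–Schmidt norm of $\theta^{1/2}\Sigma_t\theta^{1/2}$.

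In continuum units the kernel of $G$ at distance $s$ is at most $C/(s\vee\varepsilon)$ for $d=3$, and at most $C\log(2/(s\vee\varepsilon))$ for $d=2$. Hence (F2) gives
$$\operatorname{Var}\int\theta\varphi\le C2^j,\qquad F(0)\le C2^j.$$
By (F3), $0\le\Sigma_t'\le2\Sigma_t\theta\Sigma_t$ entrywise. Thus $0\le F'\le2F^2$, and $F(t)\le2F(0)$ for $t\le1/(4F(0))$. Again by (F3), the variance of $\int\theta\varphi^2$ under the tilted measure is at most $2F(t)^2$. Therefore
$$\log E_\mu\exp\Big(t\int\theta[\varphi^2]\Big)\le\frac14\qquad\text{for }|t|\le\frac1{4F(0)}.$$

Let $E_j$ denote averaging over the dyadic cubes of side $2^{-j}$, and set
$$\Xi(y)=1+\max_{0\le j\le\log_2N}\big(2^{-j/2}\|E_jy\|_\infty+2^{-j}\|E_j[y^2]\|_\infty\big).$$
The last bound, the sub-Gaussian bound in (F3), and a union bound give $\mu(\Xi>t)\le Cne^{-ct}$.

*Deterministic estimate.* For any fields $f,u$,
$$\int fu=\int f\int u+\sum_{j\ge1}\int E_jf\,(E_ju-E_{j-1}u).$$
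By the $L^1$ Poincaré inequality on cubes, $\|E_ju-E_{j-1}u\|_1\le C\min(\|u\|_1,2^{-j}\|\partial u\|_1)$. For $u=w^2$ we use the second bound, and for $u=w^3$ the geometric mean of the two. This gives
$$\Big|\int[y^2]w^2\Big|\le C\Xi\big(\|w\|_2^2+\log N\,\|w\|_2\|\partial w\|_2\big),$$
$$\Big|\int yw^3\Big|\le C\Xi\|w\|_4^2\big(\|w\|_2+\log N\,\|w\|_2^{1/2}\|\partial w\|_2^{1/2}\big).$$
Young's inequality in (4.2) now proves the claim with $K=C(\Xi\log N)^4$. ∎

### 4.2. Bounds for the integrator

For $z=(\varphi,v)$ let
$$\mathcal E(z)=1+\frac1n\Big(|v|^2+g\sum_i\varphi_i^4\Big),\qquad\mathcal M(z)=\sum_i\big(1+\varphi_i^4+v_i^4+g^2\varphi_i^8\big).$$
We call a random point $z$ *tame* if $\mathrm{KL}(z)<\infty$ and $H(z)\lesssim n$ almost surely. By (2.3), $S\ge\frac g8\sum_i\varphi_i^4-Cn$. Hence a tame point satisfies $\mathcal E\lesssim1$ and $\mathcal M\lesssim n^2$.

**Lemma 4.2.** *If $z$ is tame, then $E\mathcal M(z)\lesssim n(1+\mathrm{KL}(z))$.*

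*Proof.* Write $\mu=Z^{-1}e^{-V}\mathcal N(0,G)$. Jensen's inequality and (2.3) give
$$\log Z\ge-\ell^Cgn,\qquad V\ge\frac g8\sum_i\varphi_i^4-\ell^Cgn.$$
Since $\mathrm{KL}(z)\ge EV+\log Z$ and $1/g\le Cn$, the term $\sum_i\varphi_i^4$ obeys the claimed bound.

For the other terms, tameness gives
$$\sum_i(v_i^4+g^2\varphi_i^8)\lesssim n\max_i(v_i^2+g\varphi_i^4).$$
Under $\mu$, let $b$ be the sum of the field over the neighbours of $i$. The conditional density of $\varphi_i$ given the other sites is proportional to $\exp(-gt^4/4-(d+r/2)t^2+bt)$. Hence the conditional expectation of $e^{g\varphi_i^4/8}$ is at most $Ce^{b^2/4}$. By (F2) and (F3), $b$ is sub-Gaussian with variance parameter at most $C\ell$. Jensen's inequality therefore yields
$$E_{\hat\mu}\exp\Big(\frac c\ell\max_i(v_i^2+g\varphi_i^4)\Big)\le Cn.$$
The variational formula for relative entropy completes the proof. ∎

We control Taylor remainders by power counting. In the variables $\tilde\varphi=\sqrt g\varphi$ and $\tilde v=\sqrt gv$, the leapfrog map has bounded coefficients. Assign the weights $1,2,-1$ to $\tilde\varphi,\tilde v,h$. A *local polynomial* $p_i$ is a polynomial, of bounded degree and with bounded coefficients, in $h$ and in the variables within a bounded distance of $i$. We use two symbols.

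- $O_w(h^k)$ is a field $(g^{-1/2}p_i)_{i\in\Lambda}$, where $p_i$ is odd in $z$, divisible by $h^k$, and of weight at most $w$.
- $\mathcal O(h^k)$ is a scalar $g^{-1}\sum_ip_i$, where $p_i$ is even in $z$, vanishes at $z=0$, is divisible by $h^k$, and has weight at most $4$.

Both classes are preserved by composition with $\psi_{\theta h}$ for $|\theta|\le1$. For all $z$,
$$\begin{aligned}
|O_w(h^k)|^2&\le C\mathcal E^Ch^{2k}\mathcal M&&\text{if }w+k\le4,\\
\textstyle\sum_i|O_3(h^2)_i|^{4/3}&\le C\mathcal E^Cg^{4/3}h^{8/3}\mathcal M&&\text{if there are no linear terms},\\
|\mathcal O(h^2)|&\le C\mathcal E^C\eta^2n,\\
|\mathcal O(h^3)|&\le C\mathcal E^Cgh^3\mathcal M&&\text{if there are no quadratic terms},\\
|\mathcal O(h^k)|&\le C\mathcal E^C\varepsilon^{(k-4)/4}h^4\mathcal M&&\text{if }k\ge4.
\end{aligned}\tag{4.3}$$
Moreover, for $w\le2$ the Jacobian matrix of $O_w(h^2)$ satisfies
$$\|DO_w(h^2)\|_{\rm op}\le C\mathcal E^C\eta^2,\qquad\|DO_w(h^2)\|_{\rm HS}^2\le C\mathcal E^Ch^4\mathcal M.\tag{4.4}$$

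To verify these bounds, let $s_i$ and $u_i$ be the maxima near $i$ of $|\tilde\varphi|\vee|\tilde v|$ and of $|\tilde\varphi|\vee|\tilde v|^{1/2}$, respectively. Then
$$\sum_iu_i^4\le Cgn\mathcal E,\qquad\sum_is_i^2\le Cg\mathcal M,\qquad\sum_i(s_i^4+u_i^8)\le Cg^2\mathcal M.$$
The first of these and (2.3) imply
$$h(1+u_i)\le C\mathcal E\varepsilon^{1/4},\qquad h^2(1+u_i)^3\le C\mathcal E\eta^2,\qquad h^2\sum_i(u_i^2+u_i^6)\le C\mathcal E^2\eta^2gn.$$
Consider a monomial of weight at most $w$, divisible by $h^k$, and of degree at least $a$ in $z$. It is bounded by $h^ks_i^a$ if $u_i\le1$, and by $C\mathcal E^Ch^ku_i^{w+k}$ otherwise. Summing over $i$ gives (4.3). The Jacobian in (4.4) has boundedly many non-zero entries in each row and column, each at most $C\mathcal E^Ch^2(1+u_i)^3$. This gives (4.4).

As a first application, let $|s|\le h$. The energy error $H\circ\psi_s-H$ is $\mathcal O(h^3)$, and its quadratic term of order three is $\frac{s^3}4\langle(r-\Delta)^2\varphi,v\rangle$. By (2.1), (2.3), (4.3) and volume preservation,
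$$|\mathrm{KL}(\psi_sz)-\mathrm{KL}(z)|\le Ch^3\big(E|\varphi|^2\,\mathrm{KL}(v|\varphi)\big)^{1/2}+\frac{C\eta}nE[\mathcal E^C\mathcal M].\tag{4.5}$$
If $z$ is tame, the right side is $\lesssim\eta(1+\mathrm{KL}(z))$. In that case $\psi_sz$ is also tame, by the third line of (4.3).

**Lemma 4.3.** *Let $z$ be tame and $\chi=(O_1(h^2),O_2(h^2))$. Then*
$$\big|\mathrm{KL}(z+\chi(z))-\mathrm{KL}(z)\big|+\big|E[\langle\nabla H,\chi\rangle-\operatorname{div}\chi]\big|\lesssim\eta(1+\mathrm{KL}(z)).$$

*Proof.* Let $|a|\le1/\eta$. By (4.4), $a\chi$ is $\frac12$-Lipschitz on a convex sublevel set of $\mathcal E$ that contains the support of $z$. Thus $\mathrm{id}+a\chi$ is injective there, and
$$F(a):=\mathrm{KL}(z+a\chi(z))=\mathrm{KL}(z)+E\big[H(z+a\chi)-H(z)-\log\det(I+aD\chi)\big].$$
The position component satisfies $\sqrt g\,|a\chi^\varphi_i|\le1$. By (4.3), (4.4) and Lemma 4.2,
$$|F''(a)|\le CE\Big[|\chi|^2+\sum_ig\varphi_i^2(\chi_i^\varphi)^2+\|D\chi\|_{\rm HS}^2\Big]\lesssim\eta^4(1+\mathrm{KL}(z)).$$
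Since $F(\pm1/\eta)\ge0$, Taylor's formula gives $|F'(0)|\le\eta F(0)+\sup|F''|/\eta$. This bounds the second term. Another application of Taylor's formula bounds $|F(1)-F(0)|$. ∎

**Lemma 4.4.** *Let $z_0$ be tame and $|j|\le J+2$. Then $|H(z_j)-H(z_0)|\le n$, and*
$$|\mathrm{KL}(z_j)-\mathrm{KL}(z_0)|=\big|E[H(z_j)-H(z_0)]\big|\lesssim\eta(1+\mathrm{KL}(z_0)).$$

*Proof.* Backward error analysis [17, Chapters III and IX] provides a modified Hamiltonian
$$\tilde H=H+h^2H_2+\dots+h^{24}H_{24},\qquad H_2=\tfrac1{12}\langle v,\nabla^2S\,v\rangle-\tfrac1{24}|\nabla S|^2,$$
such that the polynomial $\tilde H\circ\psi_h-\tilde H$ is divisible by $h^{26}$. Each $H_k$ is a universal linear combination of $k$-fold Poisson brackets of $S$ and $|v|^2/2$. Each bracket raises the weight by at most one. Hence $h^kH_k=\mathcal O(h^k)$ and $\tilde H\circ\psi_h-\tilde H=\mathcal O(h^{26})$.

As long as $H\lesssim n$, (4.3) gives $|\tilde H-H|\lesssim\eta^2n$. The change of $\tilde H$ over $J+2$ steps is then $\lesssim J\varepsilon^5h^4n^2\lesssim\eta$. The first claim follows by induction on $|j|$. Together with Lemma 4.2, this also gives
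$$\big|E[H(z_j)-H(z_0)]\big|\lesssim h^2\big|EH_2(z_j)-EH_2(z_0)\big|+\eta\big(1+\mathrm{KL}(z_0)+\mathrm{KL}(z_j)\big).$$

Let $Q=\operatorname{tr}\nabla^2S=\text{const}+3g|\varphi|^2$, and write
$$H_2=\tfrac1{12}\big(\langle v,\nabla^2S\,v\rangle-Q\big)-\tfrac1{24}\big(|\nabla S|^2-Q\big)+\tfrac1{24}Q.$$
At a tame point, Lemma 4.3 with $\chi=(0,h^2\nabla^2S\,v)$ and with $\chi=(h^2\nabla S,0)$ controls $h^2$ times the expectations of the first two terms. For the third, (F1), (3.1) and Lemma 4.2 give
$$h^2g\,\big|E|\varphi|^2-E_\mu|\varphi|^2\big|\lesssim h^2g\,\varepsilon^{-1}\sqrt n\,(1+\mathrm{KL}(z))\lesssim\eta^2(1+\mathrm{KL}(z)).$$
By volume preservation, $\mathrm{KL}(z_j)=\mathrm{KL}(z_0)+E[H(z_j)-H(z_0)]$ is finite. The terms $\lesssim\eta\,\mathrm{KL}(z_j)$ can therefore be absorbed. ∎

### 4.3. Bounds between grid times

Let $\beta$ be the centred cubic B-spline. We interpolate the orbit by the $C^2$ path
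$$q(t)=\sum_j\beta(t/h-j)\Big(q_j+\frac{h^2}6\nabla S(q_j)\Big).\tag{4.6}$$
The weights $\beta(\theta-j)$ have total mass one, mean $\theta$ and variance $1/3$. For bounded $k$, we have $q_{j+k}=q_j+khv_j-\frac12k^2h^2\nabla S(q_j)+O_1(h^3)$. Hence, for $t=(j+\theta)h$ with $\theta\in[0,1]$,
$$q(t)=q_j+\theta hv_j-\tfrac12\theta^2h^2\nabla S(q_j)+O_1(h^3),\qquad(q(t),q'(t))=(\mathrm{id}+\chi)(\psi_{\theta h}z_j),\tag{4.7}$$
with $\chi$ as in Lemma 4.3.

Let $z_0$ be tame. Fix a sufficiently large number $\eta_*\lesssim\eta$, and put
$$\mathsf{err}=\eta_*(1+\mathrm{KL}(z_0)).$$
By (4.5) and Lemmas 4.3 and 4.4, for $|j|\le J$ and $|t|\le Jh$,
$$|\mathrm{KL}(z_j)-\mathrm{KL}(z_0)|\le\mathsf{err},\qquad|\mathrm{KL}(q(t),q'(t))-\mathrm{KL}(z_0)|\le\mathsf{err}.\tag{4.8}$$

The acceleration $q''$ linearly interpolates the forces $-\nabla S(q_j)$, corrected by one sixth of their second differences. Therefore $e=q''+\nabla S(q)=O_3(h^2)$. Its linear part is $(r-\Delta)e_1$, where $e_1$ is $h^2$ times a local linear field with bounded coefficients.

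Write $e=-\Delta e_1+e_2$. By (2.3), (4.3) and Lemma 4.2,
$$E\Big[|e_1|^2+g^{-1/3}\sum_i|e_{2,i}|^{4/3}\Big]\lesssim(h^4+gh^{8/3})\,n\,(1+\mathrm{KL}(z_0))\lesssim\eta(1+\mathrm{KL}(z_0)).$$
Young's inequality then gives, for every random field $w$,
$$E\langle e(t),w\rangle\le E\Big[\frac14\langle w,-\Delta w\rangle+\frac g4\sum_iw_i^4\Big]+\mathsf{err}.\tag{4.9}$$

The algorithm only sees grid times, so we must show that entropy lost between them is also lost at them. Let $\zeta$ be an independent standard Gaussian vector, and let $\rho^\flat$ be the law of
$$q^\flat=\tfrac12(q_0+q_1)+\tfrac h2\zeta.$$

**Lemma 4.5.** *Let $z_0$ be tame, and let $D=\mathrm{KL}(v_0|q_0)+\mathrm{KL}(v_1|q_1)+\mathsf{err}$. Let $\sigma_t$ be the law of $q(t)$. Then, for $0\le t\le h$ and with an absolute constant $C$,*
$$\mathrm{KL}(\rho^\flat)\ge\mathrm{KL}(q_0)-CD,\qquad h^2\mathcal I(\rho^\flat)\le CD,\qquad W^2(\sigma_tP_{h^2/4},\rho^\flat)\le Ch^2D.$$

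*Proof.* Let $s=h/\sqrt2$ and $b=(v_0+\zeta)/\sqrt2$, and set
$$p_k=\frac{q_k-q^\flat}s+\frac s2\nabla S(q^\flat),\qquad k=0,1.$$
Direct computation gives
$$\psi_s(q_0,b)=(q^\flat,-p_0),\qquad p_1=\frac{v_0-\zeta}{\sqrt2}+\frac s2\big(\nabla S(q^\flat)-\nabla S(q_0)\big).$$
The average of $(\mathcal E^C\mathcal M)(q_0,b)$ over $\zeta$ is $\lesssim\mathcal M(z_0)$. So the bounds (4.3) and (4.5) at $(q_0,b)$ have the same size as at a tame point. The same holds at $(q_0,\zeta)$.

The last term in $p_1$ is an $O_2(h^2)$ function of $(q_0,b)$, so its second moment is at most $\mathsf{err}$. Shifting a law by a vector $a$ raises its entropy relative to $\mathcal N(0,I)$ to at most twice the original value plus $|a|^2$. By rotation invariance of the Gaussian and the chain rule,
$$\mathrm{KL}(p_1|q^\flat)\le\mathrm{KL}(p_1|q_0,b)\le2\,\mathrm{KL}(v_0|q_0)+\mathsf{err}\le2D.$$
Reversing time gives $\mathrm{KL}(p_0|q^\flat)\le2D$. The first claim follows from (4.5), because
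$$\mathrm{KL}(q^\flat)=\mathrm{KL}(q^\flat,p_0)-\mathrm{KL}(p_0|q^\flat)\ge\mathrm{KL}(q_0,b)-3D.$$

The gradient of the logarithm of the density of $q^\flat$ is $-2E[\zeta|q^\flat]/h$. Since $p_0+p_1=-\sqrt2\zeta+s\nabla S(q^\flat)$, we obtain
$$\nabla\log\frac{d\rho^\flat}{d\mu}(q^\flat)=\frac1sE[p_0+p_1|q^\flat].$$
The second claim follows from (2.1).

For the third claim, let $\rho$ be the law of $q_0$ and let $0\le u\le h$. Couple the diffusion $X$ started at $q_0$ synchronously with $\bar X_t=q_0-t\nabla S(q_0)+\sqrt2B_t$. Since $\nabla^2S\ge-1$,
$$|X_{u^2/2}-\bar X_{u^2/2}|\le2\int_0^{u^2/2}|\nabla S(\bar X_t)-\nabla S(q_0)|\,dt.$$
The difference of gradients is $O_3(h)$, evaluated at $q_0$ and a standard Gaussian velocity. Hence the left side has second moment at most $h^2\mathsf{err}$.

By the Gaussian transport inequality, applied conditionally on $q_0$, each of $v_0$ and $b$ can be coupled to a standard Gaussian independent of $q_0$, with mean square distance at most $2D$. Together with (4.7), this shows that
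$$W(\sigma_t,\rho P_{t^2/2})+W(\rho^\flat,\rho P_{h^2/4})\le Ch\sqrt D.$$
By the first bound in (3.2), both $\sigma_tP_{h^2/4}$ and $\rho^\flat P_{t^2/2}$ lie within $Ch\sqrt D$ of $\rho P_{h^2/4+t^2/2}$. By the second bound in (3.2) and the second claim, $W(\rho^\flat P_{t^2/2},\rho^\flat)\le Ch\sqrt D$. ∎

Combining the lemma with (3.3) gives
$$\mathrm{KL}(\sigma_t)\ge\mathrm{KL}(\sigma_tP_{h^2/4})\ge\mathrm{KL}(q_0)-CD.$$
Apply this with $z_j$ in place of $z_0$, and use (4.8). With $D_j=\mathrm{KL}(v_j|q_j)$, we obtain
$$\mathrm{KL}(q'(t)|q(t))\le C(D_j+D_{j+1}+\mathsf{err}),\qquad jh\le t\le(j+1)h,\tag{4.10}$$
again with an absolute constant.

## 5. Proofs of main results

### 5.1. Proof of Theorem 2.1

Assume $\mathrm{KL}(\nu)<\infty$, and run the exact flow on $[-T,T]$ from $\nu\otimes\mathcal N(0,I)$. The moment assumptions of Lemma 3.1 follow from (3.1) and the Lipschitz bound on $\nabla S$.

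Let $\Gamma=\mathrm{KL}(\nu)-\mathrm{KL}(\nu\pi_T)$. The flow conserves the phase space entropy, and $q(-t)$ has the same law as $q(t)$. By convexity of relative entropy, $\bar D\le\Gamma$. The uniform density on $[-T,T]$ is at least $\kappa/2$, so convexity also gives $\mathrm{KL}(\sigma)\ge\mathrm{KL}(\nu)-2\Gamma$.

Apply Lemma 3.1 with $\sigma'=\sigma P_u$, where $u=T^2/(2+KT^2)$. Here $e=0$ and $\mathcal B(x,y)\ge-K|x-y|^2/2$. By (3.1), the terms containing $E|x-y|^2$ add up to at most half of $\mathrm{KL}(\sigma)-\mathrm{KL}(\sigma')$. Hence
$$(1-e^{-2\alpha u})\big(\mathrm{KL}(\nu)-2\Gamma\big)\le\mathrm{KL}(\sigma)-\mathrm{KL}(\sigma')\le28\,\Gamma,$$
which proves the theorem. ∎

### 5.2. The entropy balance for leapfrog trajectories

We return to the action (2.2). Let $T=Jh\ge N$, and let $\sigma$ be the law of the spline (4.6) at the random time $\tau$. Let $\rho_j$ be the law of $q_j$, and let $\rho_{\rm out}=\frac1{J+1}\sum_{j=0}^J\rho_j$.

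**Lemma 5.1.** *Let $z_0$ be tame, with a law that is invariant under $v\mapsto-v$. Put*
$$\Gamma=\mathrm{KL}(z_0)-\mathrm{KL}(\rho_{\rm out})+2\,\mathsf{err}.$$
*There is an absolute constant $C_0$ such that, for every $K_0\ge0$ and every $\sigma'$ of finite relative entropy,*
$$\mathrm{KL}(\sigma)\ge\mathrm{KL}(z_0)-C_0\Gamma,\tag{5.1}$$
$$\mathrm{KL}(\sigma)-\mathrm{KL}(\sigma')\le C_0\Gamma+K_0\varepsilon^2W^2(\sigma,\sigma')+\frac1\lambda\int(K-K_0)_+^2\,d\sigma'.\tag{5.2}$$

*Proof.* All constants $C$ in this proof are absolute. By symmetry, $\rho_{-j}=\rho_j$ and $D_{-j}=D_j$. Convexity and (4.8) give
$$\frac1{J+1}\sum_{j=0}^JD_j+\mathsf{err}\le\Gamma.$$
By (4.10), $\bar D\le C\Gamma$.

Let $\kappa_j=\int_{jh}^{(j+1)h}\kappa\le1/J$ for $-J\le j<J$, and let $\bar\rho=\sum_j\kappa_j\rho_j$. Then $\rho_{\rm out}$ is $\frac14\bar\rho$ plus $\frac34$ times another mixture of the $\rho_j$. Consequently $\mathrm{KL}(\bar\rho)\ge\mathrm{KL}(z_0)-4\Gamma$.

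Now mix the laws of the $z_j$ with the weights $\kappa_j$. By convexity, the quantity $D$ of Lemma 4.5 for this mixture is at most $C\Gamma$. The associated midpoint law $\bar\rho^\flat$ therefore satisfies
$$\mathrm{KL}(\bar\rho^\flat)\ge\mathrm{KL}(z_0)-C\Gamma,\qquad h^2\mathcal I(\bar\rho^\flat)\le C\Gamma.$$
The law $\bar\rho^\flat$ is also the mixture of the individual midpoint laws. The third bound of Lemma 4.5 for each $z_j$, and convexity of $W^2$, give
$$W^2(\sigma P_{h^2/4},\bar\rho^\flat)\le Ch^2\Gamma.$$
Now (5.1) follows from (3.3).

For (5.2) we apply Lemma 3.1. Its assumptions hold because the spline and its derivatives are bounded and $e^{S/2}$ is $\mu$-integrable. Let $w=x-y$. Lemma 4.1, (4.9) and $T^{-2}\le\varepsilon^2$ yield
$$\mathrm{KL}(\sigma)-\mathrm{KL}(\sigma')\le C\Gamma+E\Big[K(y)\varepsilon^2|w|^2-\frac g4\sum_iw_i^4\Big].$$
Use $at^2-gt^4/4\le a^2/g$ at each site, with $a=\varepsilon^2(K(y)-K_0)_+$. Since $\varepsilon^4n/g=1/\lambda$, this gives (5.2). ∎

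We also need that trajectories do not concentrate on rare events. Let $R\lesssim1$, let $0\le F\le1$, and let $X$ be one of the points $q_j$ or $q(t)$, viewed as a function of $z_0$. Then
$$p:=\int_{\{H\le Rn\}}F(X)\,d\hat\mu\qquad\text{satisfies}\qquad1+\log\frac1{\mu(F)}\le(1+\eta_*)\Big(1+\log\frac1p\Big).\tag{5.3}$$
To see this, give $z_0$ the density $p^{-1}F(X)1_{\{H\le Rn\}}$ with respect to $\hat\mu$. Then
$$\mathrm{KL}(z_0)=E\log F(X)+\log\frac1p\le\log\frac1p,\qquad\mathrm{KL}(X)\ge E\log F(X)+\log\frac1{\mu(F)}.$$
Now (5.3) follows from (4.8).

### 5.3. Proof of Theorem 2.2

The constants are chosen in the following order.

1. Let $B=C\log^{16}N$ and $L=4B+C\ell$, with $C$ large.
2. Let $K_0=C(L\log N)^4$, with $C$ large.
3. Let $a_1$ be a large absolute constant.
4. Fix $R\lesssim1$ such that $R\ge\ell(1+5k_1)$ and $\hat\mu(H>Rn)\le e^{-2L}$.
5. Choose $a_2$ large.

The fourth choice is possible because $E_{\hat\mu}e^{H/2}\le e^{Cn\log N}$. Indeed, $S\ge\frac g8\sum_i\varphi_i^4-Cn$ everywhere, and $S\le Cn$ on $[-1,1]^\Lambda$.

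*(i) Thermalization.* In Step 1, condition each initial velocity on $|v_0|^2\le8n\ell$. The excluded event has probability at most $e^{-n\ell}$. So the output changes by at most $k_1e^{-n\ell}$ in total variation. By Lemma 4.4, each transition now increases $S$ by at most $5n\ell$. All trajectories therefore start in $\{H\le Rn\}$.

If the current law is $\nu$, then $\mathrm{KL}(z_0)\le\mathrm{KL}(\nu)+1$. Apply Lemma 5.1 with $\sigma'=\mu$ and with the threshold $K_0$ replaced by zero. By (4.1),
$$\mathrm{KL}(z_0)\le2C_0\Gamma+\lambda^{-1}\mu(K^2)\le2C_0\Gamma+C\log^{16}N.$$
For small $\eta_*$, this gives
$$\mathrm{KL}(\rho_{\rm out})\le(1-c_0)\,\mathrm{KL}(\nu)+c_0B/2\tag{5.4}$$
with an absolute constant $c_0>0$. After $O(\log n)$ transitions the entropy is at most $B$.

A law $\nu$ with $\mathrm{KL}(\nu)\le B$ gives mass at most $1/2$ to $\{d\nu/d\mu>e^{2B+2}\}$. Hence it can be written as
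$$\nu=\tfrac12\nu'+\tfrac12\nu'',\qquad\nu'\le2e^{2B+2}\mu,\qquad\mathrm{KL}(\nu'')\le2B+4.$$
By (5.4), a bounded number of transitions brings the entropy of $\nu''$ back to $B$, and we split again. For large $a_1$, the $k_1$ transitions allow $\lceil2\ell\rceil$ splittings.

The components $\nu'$ continue to evolve after they have been split off. Let $U$ be the unadjusted kernel, killed if $H(z_0)>Rn$. We may assume that $(1+\eta_*)^{k_1}\le2$. Iterating (5.3) gives
$$\mu(U^kF)\le2\mu(F)^{1/2}\qquad\text{for }k\le k_1.$$
Conditioning the velocities multiplies probabilities by at most $(1-e^{-n\ell})^{-k_1}\le2$. Thus the law $\nu_1$ at the end of Step 1 satisfies, for every measurable set $A$,
$$\nu_1(A)\le k_1e^{-n\ell}+2^{-2\ell}+8e^{2B+2}\mu(A)^{1/2}.$$
By the choice of $L$,
$$\sup_{\mu(A)\le e^{-L}}|\nu_1(A)-\mu(A)|\le\delta/2.\tag{5.5}$$

*(ii) Conductance.* Let $A$ have measure $p=\mu(A)\in[e^{-L},1/2]$. Give $z_0$ the law $\hat\mu$ conditioned on $\{q_0\in A,\ H\le Rn\}$. This event has probability at least $p(1-e^{-L})$, so
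$$\log(1/p)\le\mathrm{KL}(z_0)\le\log(1/p)+2e^{-L}.$$

Take $\sigma'=\sigma P_u$ with $u=1/(2K_0\varepsilon^2)$. Applying (5.3) to $P_uF$ gives $\sigma'(F)\le4e^L\mu(F)^{1/2}$ for $0\le F\le1$. By (4.1) and the choice of $K_0$,
$$\int(K-K_0)_+^2\,d\sigma'\le e^{-L}.$$
By (3.1), the Wasserstein term in (5.2) is at most half of the left side. By (F1) and (3.1), the left side is at least $c\,\mathrm{KL}(\sigma)/K_0$. Together with (5.1), we obtain
$$\log(1/p)\le CK_0(\Gamma+e^{-L}).\tag{5.6}$$

Let $a=\rho_{\rm out}(A^c)$ be the probability that the proposal leaves $A$. The binary entropy of $a$ is at most $2\sqrt a$. Data processing therefore gives
$$\mathrm{KL}(\rho_{\rm out})\ge(1-a)\log(1/p)-2\sqrt a.$$
Insert this into (5.6), and divide by $\log(1/p)\ge\log2$. The result is $1\le CK_0(\sqrt a+e^{-L}+\eta_*)$. For large $N_0$ and $a_2$, it follows that $a\ge cK_0^{-2}$.

It remains to bound rejections. Fix $j$, and let $b$ be the probability that $H(z_j)>H(z_0)$. If $b>0$, conditioning $z_0$ on this event raises its entropy by exactly $\log(1/b)$. Lemma 4.4 for the conditioned law yields
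$$E\big(H(z_j)-H(z_0)\big)_+\le b\,\eta_*\big(1+\mathrm{KL}(z_0)+\log(1/b)\big)\le\eta_*(L+3).$$
For large $a_2$ this is at most $a/2$. Since $1-\min(1,e^{-t})\le t_+$, the kernel $\pi$ of Step 2 satisfies
$$\int_A\pi(x,A^c)\,\mu(dx)\ge\Phi\,\mu(A),\qquad\Phi=cK_0^{-2},\tag{5.7}$$
whenever $e^{-L}\le\mu(A)\le1/2$.

*(iii) Conclusion.* For a lazy reversible kernel satisfying (5.7), Lovász and Simonovits [21, Corollary 1.5] show that
$$d_{\rm TV}(\nu_1\pi^k,\mu)\le\omega+\omega\,e^L(1-\Phi^2/2)^k,$$
where $\omega$ is the left side of (5.5). This is at most $\delta$ once $k\ge2L/\Phi^2$. Since $2L/\Phi^2\lesssim1$, this determines $a_3$.

Each transition uses at most $J+1$ gradient evaluations, and each evaluation costs $O(n)$ operations. This gives the stated cost. ∎
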